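\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\covol}{covol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
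\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[A linear bound for $p$-Selmer ranks]{A linear bound for the $p$-Selmer rank of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how fast the $p$-Selmer group of a fixed elliptic curve can grow with the prime $p$. For every elliptic curve over a number field of degree $d$, we prove that its dimension is at most $(3+o(1))dp$. Descent via class groups gives $O(p^2)$. A linear bound for the corank of the Tate--Shafarevich group was proved by Coates, Liang and Sujatha for curves over $\Q$ with complex multiplication, at ordinary primes.

More generally, for an abelian variety of dimension $g$ we replace the bound $O(p^{2g})$ by $O(p^g)$, and we do the same for the cohomology with restricted ramification of any symplectic Galois module of order $p^{2g}$.
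\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a number field $F$ of degree $d$ and absolute discriminant $D_F$, and an elliptic curve $E/F$. For each prime $p$ there is an exact sequence
\[
0\to E(F)/pE(F)\to \Sel^{(p)}(E/F)\to \Sha(E/F)[p]\to 0 .
\]
If $\Sha(E/F)$ is finite, then for all large $p$ the dimension of the Selmer group is the rank of $E(F)$. Over $\Q$, finiteness is known in analytic rank at most one, by the work of Gross--Zagier and Kolyvagin \cite{Kol}. In general the dimension is not known to stay bounded, and neither is the $\Z_p$-corank $t_p$ of $\Sha(E/F)[p^\infty]$. One can at least ask how fast they can grow.

The usual method of $p$-descent \cite{SS} compares the Selmer group with the units and the class group of an \'etale algebra of degree $p^2-1$, and gives the bound $O(p^2)$. Coates, Liang and Sujatha \cite{CLS1,CLS2} used Iwasawa theory to prove that, if $E/\Q$ has complex multiplication, then $t_p\le(\frac12+\varepsilon)p$ for all sufficiently large primes of good ordinary reduction. As far as we know, no linear bound has been proved for general elliptic curves, even over $\Q$.

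\begin{example}
The curve $y^2+y=x^3+x^2-2x$ has conductor $389$ and rank two, and does not have complex multiplication. For large $p$, a point of order $p$ generates a field of degree $p^2-1$ and root discriminant $O(p)$. The standard bound for the class number of this field allows the $p$-Selmer group to have dimension as large as $(\frac12+o(1))p^2$.
\end{example}

Our main result is a linear bound for all elliptic curves over all number fields.

\begin{theorem}\label{main}
Let $E/F$ be an elliptic curve and let $\varepsilon>0$. For every sufficiently large prime $p$,
\[
\dim_{\Fp}\Sel^{(p)}(E/F)\le (3+\varepsilon)\,d\,p .
\]
In particular, the same bound holds for $\dim_{\Fp}\Sha(E/F)[p]$ and for $t_p$.
\end{theorem}

This is a special case of the following effective estimate, which is uniform in the variety and in the field.

\begin{theorem}\label{abelian}
Let $A/F$ be an abelian variety of dimension $g\ge1$, let $\cL$ be a symmetric ample line bundle on $A$, and let $N$ be the norm of the product of the primes of bad reduction. For every odd prime $p$ not dividing $N\cdot h^0(A,\cL)$,
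\[
|\Sel^{(p)}(A/F)|\le \Big(c(g)\,d^3\,(D_FN)^{5/d}\,p^g(\log p)^4\Big)^{3dp^g},
\]
where $c(g)$ is an effective constant depending only on $g$. Hence, for fixed $A/F$, we have $\dim_{\Fp}\Sel^{(p)}(A/F)\le(3g+o(1))\,d\,p^g$ as $p\to\infty$.
\end{theorem}

The order of magnitude is explained by the Weil pairing alone. Let $G_F=\Gal(\bar F/F)$. By a \textit{symplectic module} we mean a non-zero finite discrete $\Fp[G_F]$-module $M$ with a perfect, alternating, $G_F$-equivariant pairing $e:M\times M\to\mu_p$.

\begin{theorem}\label{modules}
Let $S$ be a finite set of primes of $F$ and let $g\ge1$. There is a constant $c=c(F,S,g)$ with the following property. If $p$ is an odd prime, and $M$ is a symplectic module of order $p^{2g}$ that is unramified outside $S$ and $p$, then the classes in $H^1(F,M)$ unramified outside $S$ and $p$ form a space of dimension at most $c\,p^g$.
\end{theorem}

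\begin{remark}
In the case treated by Coates, Liang and Sujatha, their constant $\frac12$ is better than ours. We do not obtain a sublinear bound, and all of these estimates are far from the conjectured vanishing of $\Sha(E/F)[p]$ for large $p$.
\end{remark}

\begin{remark}
Theorem \ref{modules}, with $g=1$, applies to every two-dimensional representation over $\Fp$ with cyclotomic determinant. For instance, it gives the bound $O(p)$ for the mod $p$ Selmer groups, at the central twist, of a newform with rational coefficients and trivial character.
\end{remark}

\begin{remark}
One can also fix $p$ and vary the curve. For $E/\Q$ with good reduction at $p$, Theorem \ref{abelian} gives $|\Sel^{(p)}(E/\Q)|\ll_pN^{15p}$, whereas the class number bound has an exponent of order $p^2$. This is an improvement only for large $p$.
\end{remark}

\subsection{The obstruction algebra}
Let $M$ be a symplectic module of order $n^2$. A class $\xi\in H^1(F,M)$ determines a central simple algebra $\cA_\xi$ of dimension $n^2$. For elliptic curves this is the obstruction algebra of O'Neil \cite{ON} and of Cremona, Fisher, O'Neil, Simon and Stoll \cite{CFOSS1}. It goes back to Cassels \cite{Cas} that the obstruction vanishes on the Selmer group, so that $\cA_\xi$ is a matrix algebra.

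Bounding a class number amounts to representing each class by a short vector in a space of dimension about $n^2$. We instead represent $\xi$ by a short element of $\cA_\xi$ of \textit{rank one}. Such elements form a cone of dimension only $2n-1$, and this is the source of the saving.

\subsection{Heisenberg lattices and geometry of numbers}
The algebra $\cA_\xi$ acts on a lattice of rank $n$, which carries a metric invariant under the Heisenberg group. Over $\R$ this structure does not depend on $\xi$. Radi\v{c}evi\'c \cite{Rad} applied Minkowski's theorem to such lattices to find small splitting fields for elements of $\Sha$. Short elements of maximal orders were used in \cite{CFOSS3} and \cite{IRS} to trivialise matrix algebras.

We need vectors that are both short and in sufficiently general position. By an argument of Bost \cite{Bost}, our lattices are close to semistable. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} then shows that a random vector of length about $\sqrt n\log n$ will do.

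\subsection{Cubic invariants}
To distinguish the classes we use invariants of their short representatives, as Ellenberg and Venkatesh \cite{EV} did in counting number fields. Our invariants have degree three on $\cA_\xi$, whatever the value of $p$. They are a form of the bispectrum of signal processing, see \cite{BBK}, and see \cite{Katz} for related invariants of the Heisenberg group.

The values of these invariants are algebraic numbers with bounded denominators. So if two representatives are close at the infinite places, then most of their invariants are equal. The linearity test of Blum, Luby and Rubinfeld \cite{BLR} shows that the two classes then coincide. Counting well-separated points in a ball finishes the proof.

\subsection{Organization of the paper}
Section \ref{prelim} collects the facts on differents and lattices that we use. In Section \ref{algebra} we define the algebras $\cA_\xi$ and their cubic invariants, and show that the invariants determine $\xi$. Section \ref{integral} constructs integral models, and Section \ref{arch} constructs the short elements of rank one. The three theorems are proved in Section \ref{bounds}.

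\section{Preliminaries}\label{prelim}

\subsection{Galois cohomology and differents}
Throughout, $p$ is an odd prime. For each place $v$ of $F$ we fix an embedding $\bar F\to\bar F_v$, and write $G_v\subset G_F$ for the decomposition group. If $v$ is finite, $I_v$ denotes the inertia group. A class in $H^1(F,M)$ is \textit{unramified} at $v$ if its restriction to $I_v$ is zero, or equivalently if its restriction to $G_v$ is inflated from $H^1(G_v/I_v,M^{I_v})$. If $v$ is infinite and $M$ is killed by $p$, then $H^1(F_v,M)=0$.

\begin{lemma}\label{different}
Let $K/F$ be a finite Galois extension, let $T$ be a finite set of primes of $F$, and let $\fd$ be the part of the different of $K/F$ lying above $T$. Let $b$ be a positive integer such that, for each $v\in T$ of residue characteristic $\ell$, the $\ell$-part of the ramification index $e_v$ divides $b$. Then
\[
\Nm(\fd)^{1/[K:\Q]}\le b\prod_{v\in T}\Nm(v)^{1/d}.
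\]
\end{lemma}
\begin{proof}
The exponent in $\fd$ of a prime $\mathfrak P\mid v$ is at most $e_v-1+\mathrm{ord}_{\mathfrak P}(e_v)$, by \cite[Theorem III.2.6]{Neu}. Hence $\fd$ divides the ideal of $\cO_K$ generated by $b\prod_{v\in T}v$.
\end{proof}

\subsection{Slopes}
Our reference is \cite[Appendix A]{Bost}. A \textit{hermitian lattice} over a number field $K$ is a non-zero finitely generated projective $\cO_K$-module $\Lambda$, with a hermitian norm $|\cdot|_\tau$ on $\Lambda\otimes_\tau\C$ for each $\tau:K\to\C$, compatible with complex conjugation. Its slope is
\[
\mu(\Lambda)=\frac{\widehat{\deg}\,\Lambda}{[K:\Q]\operatorname{rank}\Lambda},
\]
where for $K=\Q$ we have $\widehat{\deg}\,\Lambda=-\log\covol\Lambda$. We write $\mu_{\max}(\Lambda)$ for the largest slope of a non-zero submodule, and call $\Lambda$ \textit{semistable} if $\mu_{\max}(\Lambda)=\mu(\Lambda)$. We use the following standard facts.
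\begin{enumerate}[label=(\roman*)]
\item Among the submodules of slope $\mu_{\max}(\Lambda)$ there is one that contains all the others.
\item The dual $\Lambda^\vee=\mathrm{Hom}(\Lambda,\cO_K)$ has slope $-\mu(\Lambda)$, and is semistable if $\Lambda$ is.
\item The invariant $\mu_{\max}$ is unchanged by extension of the base field. Its value on an orthogonal sum is the largest of its values on the summands.
\item For a non-zero ideal $\mathfrak a$, we have $\mu_{\max}(\mathfrak a^{-1}\Lambda)=\mu_{\max}(\Lambda)+\log\Nm(\mathfrak a)/[K:\Q]$.
\end{enumerate}

A hermitian lattice $\Lambda$ of rank $n$ over $F$ gives a Euclidean lattice $\Lambda_\Z$ of rank $dn$, with norm $\|s\|^2=\sum_{\tau:F\to\C}|s|_\tau^2$. We denote the Euclidean dual by a star.

\begin{lemma}\label{restriction}
Suppose that $\mu_{\max}(\Lambda^\vee)\le\log R_0$. Then every sublattice of $(\Lambda_\Z)^*$ of rank $k\ge1$ has covolume at least $(R_0D_F^{1/d})^{-k}$.
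\end{lemma}
\begin{proof}
The trace pairing identifies $(\Lambda_\Z)^*$ isometrically with $P_\Z$, where $P=\fd_{F/\Q}^{-1}\Lambda^\vee$. Let $K$ be the Galois closure of $F$ over $\Q$. The natural map
\[
P_\Z\otimes_\Z\cO_K\to\bigoplus_{\tau:F\to K}P\otimes_{\cO_F,\tau}\cO_K
\]
is injective, and is an isometry at each infinite place. By (iii) and (iv), we get $\mu_{\max}(P_\Z)\le\mu_{\max}(P)\le\log R_0+\frac1d\log D_F$.
\end{proof}

\subsection{Random lattice vectors}
Put $\kappa_m=10(2+\log m)$. The following is the main theorem of \cite{RS}.

\begin{theorem}[Regev--Stephens-Davidowitz]\label{reverse}
Let $\Gamma$ be a Euclidean lattice of rank $m$, all of whose non-zero sublattices have covolume at least $1$. Then $\sum_{y\in\Gamma}\exp(-\pi\kappa_m^2\|y\|^2)\le 3/2$.
\end{theorem}

\begin{lemma}\label{random}
Let $\Gamma$ be a Euclidean lattice of rank $m$. Suppose that every sublattice of $\Gamma^*$ of rank $k\ge1$ has covolume at least $R^{-k}$. Then there is a probability measure on $\Gamma$ such that
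\begin{enumerate}[label=(\roman*)]
\item every proper subspace of $\Gamma\otimes\Q$ has measure at most $1/400$;
\item the set of $s$ with $\|s\|>500\,\kappa_mR\sqrt m$ has measure at most $1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $q=600$ and $r=q\kappa_mR$. We give $s\in\Gamma$ the mass $\exp(-\pi\|s\|^2/r^2)/\Theta(r)$, where $\Theta(r)$ is the sum of the numerators. By Poisson summation,
\begin{equation}\label{poisson}
\Theta(r)=\frac{r^m}{\covol\Gamma}\sum_{y\in\Gamma^*}\exp(-\pi r^2\|y\|^2)\ge\frac{r^m}{\covol\Gamma}.
\end{equation}
Poisson summation on a coset of $q\Gamma$, together with Theorem \ref{reverse} for $R\,\Gamma^*$, gives
\[
\sum_{s\in s_0+q\Gamma}\exp(-\pi\|s\|^2/r^2)\le\frac{r^m}{q^m\covol\Gamma}\sum_{y\in\Gamma^*}\exp(-\pi\kappa_m^2R^2\|y\|^2)\le\frac{3\,\Theta(r)}{2q^m}.
\]
A proper subspace meets at most $q^{m-1}$ cosets, so it has measure at most $3/(2q)$. This proves (i).

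For (ii) we argue as in \cite{Ban}. The identity in \eqref{poisson} holds for all $r>0$, and shows that $r^{-m}\Theta(r)$ is a decreasing function of $r$. Taking the logarithmic derivative, we find that the mean of $\|s\|^2$ is at most $mr^2/(2\pi)$. Since $2q/\sqrt{2\pi}<500$, Markov's inequality gives (ii).
\end{proof}

\section{The obstruction algebra and its invariants}\label{algebra}

From now on $M$ is a symplectic module of order $n^2$, and $K=F(M)$ is the field cut out by the action of $G_F$ on $M$. Note that $\mu_p\subset K$.

\subsection{Twisted group algebras}
Let $e^{1/2}:M\times M\to\mu_p$ be the square root of the pairing $e$. Define an $\bar F$-algebra by
\[
\cA=\bigoplus_{x\in M}\bar Fu_x,\qquad u_xu_y=e^{1/2}(x,y)\,u_{x+y}.
\]
We have $u_0=1$, $u_x^{-1}=u_{-x}$ and $u_hu_xu_h^{-1}=e(h,x)u_x$. So the lines $\bar Fu_x$ are the distinct eigenspaces for conjugation by the $u_h$. It follows that $\cA$ is simple with centre $\bar F$, and hence is an algebra of $n\times n$ matrices. The matrix trace satisfies $\Tr(u_0)=n$, and $\Tr(u_x)=0$ for $x\neq0$. The \textit{Heisenberg group} is the finite group $\cH=\{\zeta u_x:\zeta\in\mu_p,\ x\in M\}$. It spans $\cA$.

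The group $G_F$ acts on $\cA$ by $\sigma(cu_x)=\sigma(c)u_{\sigma x}$. A cocycle $\xi:G_F\to M$ defines a twisted action $\sigma_\xi(a)=u_{\xi_\sigma}\sigma(a)u_{\xi_\sigma}^{-1}$, for which
\begin{equation}\label{twisted}
\sigma_\xi(u_x)=e(\xi_\sigma,\sigma x)\,u_{\sigma x}.
\end{equation}

\begin{definition}
The \textit{obstruction algebra} $\cA_\xi$ is the algebra of fixed points of the twisted action.
\end{definition}

By Galois descent, $\cA_\xi$ is a central simple $F$-algebra with $\cA_\xi\otimes_F\bar F=\cA$. If $\xi'_\sigma=\xi_\sigma+h-\sigma h$, then conjugation by $u_h$ is an isomorphism $\cA_\xi\to\cA_{\xi'}$, and it preserves $\cH$. The same constructions apply over each completion $F_v$.

\begin{lemma}\label{split}
If the class of $\xi$ is unramified at every finite place, then $\cA_\xi\cong\End(V_\xi)$ for an $F$-vector space $V_\xi$ of dimension $n$.
\end{lemma}
\begin{proof}
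First let $\xi=0$. The element $\iota=n^{-1}\sum_xu_x$ lies in $\cA_0$ and has trace $1$. Moreover
\[
\iota^2=n^{-2}\sum_{z\in M}u_z\sum_{x\in M}e^{1/2}(x,z)=1.
\]
So $(1+\iota)/2$ is an idempotent of rank $(n+1)/2$. The index of $\cA_0$ divides both $n$ and $(n+1)/2$, and is therefore $1$.

In general, by the Albert--Brauer--Hasse--Noether theorem, it is enough to split $\cA_\xi\otimes F_v$ for every $v$. If $v$ is infinite, this algebra is isomorphic to $\cA_0\otimes F_v$. If $v$ is finite, we may assume that $\xi|_{G_v}$ is inflated from $G_v/I_v\cong\widehat\Z$, and sends Frobenius to some $h\in M^{I_v}$. As $\cH^{I_v}$ is finite, there is a continuous cocycle $c:G_v/I_v\to\cH^{I_v}$ that sends Frobenius to $u_h$. It lifts $\xi|_{G_v}$. The operators $c_\sigma\circ\sigma$ define a semilinear action of $G_v$ on $V_0\otimes\bar F_v$. Its fixed points form an $\cA_\xi\otimes F_v$-module of dimension $n$ over $F_v$, so the algebra is split.
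\end{proof}

For such a cocycle we identify $\cA$ with $\End(V_\xi\otimes\bar F)$. The twisted action then becomes the natural Galois action.

\subsection{The cubic invariants}
For $a\in\cA$ and $x,y\in M$, put
\[
f_a(x)=\Tr(u_xa),\qquad B_a(x,y)=f_a(x)f_a(y)f_a(-x-y).
\]

\begin{lemma}\label{invariance}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The function $B_a$ is unchanged when $a$ is conjugated by an element of $\cH$.
\item If $a\in\cA_\xi$ and $\sigma\in G_F$, then
\[
\sigma(f_a(x))=e(\xi_\sigma,\sigma x)f_a(\sigma x),\qquad\sigma(B_a(x,y))=B_a(\sigma x,\sigma y).
\]
In particular, $B_a$ takes values in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $a$ by $u_hau_h^{-1}$ multiplies $f_a(x)$ by $e(x,h)$. The first formula in (ii) follows from \eqref{twisted}. In both cases the extra factor is a character of $M$, so it cancels in the product that defines $B_a$.
\end{proof}

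The next proposition says that the class of $\xi$ can be recovered from most of the values of $B_a$. Its proof adapts the majority argument of \cite{BLR}.

\begin{proposition}\label{recover}
Let $a\in\cA_\xi$ and $a'\in\cA_{\xi'}$. Suppose that
\[
B_a(x,y)=B_{a'}(x,y)\neq0
\]
for all but a proportion $\eta<1/6$ of the pairs $(x,y)\in M^2$. Then $\xi$ and $\xi'$ are cohomologous.
\end{proposition}
\begin{proof}
Call a pair \textit{good} if it satisfies the displayed condition. Put $\phi(x)=f_a(x)/f_{a'}(x)$ whenever both terms are non-zero. For a good pair, $\phi$ is defined at $x$, $y$ and $-x-y$, and the product of these three values is $1$.

For $z\in M$, put $q_z(x)=\phi(x+z)/\phi(x)$ whenever this is defined. For a proportion at least $1-2\eta$ of the pairs $(x,y)$, both $(x+z,y)$ and $(x,y+z)$ are good. For these pairs,
\[
\phi(x+z)\phi(y)=\phi(-x-y-z)^{-1}=\phi(x)\phi(y+z),
\]
and so $q_z(x)=q_z(y)$. Let $\pi_c$ be the proportion of $x\in M$ for which $q_z(x)$ is defined and equal to $c$. Then $\sum_c\pi_c^2\ge1-2\eta$ and $\sum_c\pi_c\le1$. Hence there is a unique value $\psi(z)\in\bar F^\times$ that $q_z$ takes on more than two thirds of $M$.

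Given $z$ and $z'$, we can therefore find an $x$ with
\[
q_z(x)=\psi(z),\qquad q_{z'}(x+z)=\psi(z'),\qquad q_{z+z'}(x)=\psi(z+z').
\]
It follows that $\psi(z+z')=\psi(z)\psi(z')$. Since $e$ is perfect, $\psi=e(h,\cdot)$ for some $h\in M$.

Now let $\beta=\xi-\xi'$. By Lemma \ref{invariance}(ii), we have $\sigma(q_z(x))=e(\beta_\sigma,\sigma z)\,q_{\sigma z}(\sigma x)$. Comparing the most frequent values of the two sides gives
\[
e(\sigma h,\sigma z)=\sigma(\psi(z))=e(\beta_\sigma,\sigma z)\,\psi(\sigma z)=e(\beta_\sigma+h,\sigma z)
\]
for every $z$. Thus $\beta_\sigma=\sigma h-h$.
\end{proof}

\section{Integral models}\label{integral}

In this section we construct a lattice in $V_\xi$ that is nearly stable under $\cH$. In general the failure of stability is bounded by the different of $K/F$. For an abelian variety with good reduction above $p$, the primes above $p$ contribute nothing, although they ramify in $K$. This refinement is needed only for the constants in Theorems \ref{main} and \ref{abelian}.

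\subsection{Local models}
\begin{definition}
We say $M$ is \textit{integral} at a finite place $v$ if $V_0\otimes F_v$ contains an $\cO_v$-lattice whose span over the ring of integers of $\bar F_v$ is stable under $\cH$.
\end{definition}

\begin{lemma}\label{good}
Let $\cL$ be a symmetric ample line bundle on a non-zero abelian variety $A/F$, and suppose that $p\nmid h^0(A,\cL)$. Then the commutator pairing of $\cL^p$ makes $A[p]$ a symplectic module, which is integral at every place of good reduction.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the theta group of $\cL^p$, see \cite[\S23]{Mum}. It is an extension by $\mathbb G_m$ of a finite subgroup of $A$ that contains $A[p]$, and it acts on $H^0(A,\cL^p)$. On $A[p]$ its commutator pairing $e$ is the Weil pairing attached to the polarization $\phi_\cL$. This is perfect, because $\deg\phi_\cL=h^0(A,\cL)^2$ is prime to $p$.

The symmetry of $\cL$ gives an automorphism $\delta$ of $\mathcal G$, defined over $F$, that fixes the scalars and induces $-1$ on the quotient. A point $x\in A[p]$ has exactly two lifts $\pm z$ with $\delta(z)=z^{-1}$. The scalar $z^p$ is then its own inverse, so exactly one of the two lifts has $p$-th power $1$. Call this lift $z_x$. The element $e^{1/2}(x,y)^{-1}z_xz_y$ has both defining properties of $z_{x+y}$, and $\sigma(z_x)$ has both defining properties of $z_{\sigma x}$. Hence $u_x\mapsto z_x$ makes $H^0(A,\cL^p)$ a module over $\cA_0$.

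Let $v$ be a place of good reduction. Extend $A$ to an abelian scheme over $\cO_v$, extend $\cL^p$ to a line bundle on it, and let $\Gamma$ be the lattice of global sections. Let $\cO'$ be the ring of integers of $F_v(A[p])$. Each $x\in A[p]$ extends to a section over $\cO'$. The line bundle and its translate by this section are isomorphic on the generic fibre. They are therefore isomorphic over $\cO'$, since the special fibre is an irreducible principal divisor. So some scalar multiple $cz_x$ is an automorphism of $\Gamma\otimes\cO'$. Taking $p$-th powers shows that $c$ is a unit. Thus $\Gamma\otimes\cO'$ is stable under $\cH$.

Finally, choose a simple $\cA_0\otimes F_v$-submodule of $\Gamma\otimes F_v$. It is isomorphic to $V_0\otimes F_v$, and its intersection with $\Gamma$ is the required lattice.
\end{proof}

\subsection{Global models}
Fix a finite set $\Sigma$, possibly empty, of finite places at which $M$ is integral. Let $H^1_\Sigma(F,M)$ be the group of classes that are unramified at every finite place and trivial at every place in $\Sigma$. Let $\fd$ be the part of the different of $K/F$ prime to $\Sigma$, and put
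\begin{equation}\label{rho}
\rho_0=\Nm(\fd)^{1/[K:\Q]},\qquad\rho=\rho_0D_F^{1/d}.
\end{equation}
When $\Sigma$ is empty, $\rho$ is the root discriminant of $K$.

Let $\xi$ be a cocycle with class in $H^1_\Sigma(F,M)$. Let $L$ be the fixed field of the group of $\sigma\in G_K$ with $\xi_\sigma=0$. Then $L/F$ is a finite Galois extension. On each inertia group $\xi$ is a coboundary, so $L/K$ is unramified at all finite places. By \eqref{twisted}, the group $\cH$ acts on $V_\xi\otimes L$ and is normalised by $\Gal(L/F)$.

\begin{proposition}\label{lattice}
There are an $\cO_F$-lattice $\Lambda\subset V_\xi$ and an $\cH$-stable $\cO_L$-lattice $W\subset V_\xi\otimes L$ with
\[
\fd W\subset\Lambda\otimes_{\cO_F}\cO_L\subset W.
\]
\end{proposition}
\begin{proof}
For $v\in\Sigma$, conjugation by an element of $\cH$ identifies $\cA_\xi\otimes F_v$ with $\cA_0\otimes F_v$. So $V_\xi\otimes F_v$ contains a lattice that becomes $\cH$-stable after extension of scalars. Choose an $\cO_F$-lattice $\Lambda_0\subset V_\xi$ with these completions at the places in $\Sigma$, and put
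\[
W=\sum_{x\in M}u_x(\Lambda_0\otimes\cO_L),\qquad\Lambda=W\cap V_\xi.
\]
Then $W$ is stable under $\cH$ and under $\Gal(L/F)$, and it contains $\Lambda\otimes\cO_L$.

We check the other inclusion locally on $F$. Above $\Sigma$ we have $W=\Lambda_0\otimes\cO_L$, so there is nothing to prove. At any other prime, choose a local basis $(b_i)$ of $\cO_L$ over $\cO_F$, and let $(b_i^*)$ be its dual basis for the trace. Since $L/K$ is unramified, the $b_i^*$ lie locally in $\fd^{-1}\cO_L$. The sum $\sum_ib_i^*\sigma(b_i)$ is $1$ for $\sigma=1$, and $0$ for every other $\sigma\in\Gal(L/F)$. So for $z\in W$ we have
\[
z=\sum_ib_i^*\sum_{\sigma\in\Gal(L/F)}\sigma(b_iz).
\]
Each inner sum lies in the localisation of $\Lambda$, as required.
\end{proof}

\section{The theory at the infinite places}\label{arch}

\subsection{Heisenberg invariant metrics}
For each infinite place $v$, fix an $\cH$-invariant hermitian norm on $V_0\otimes\bar F_v$. If $v$ is real, we take it to be invariant under complex conjugation as well. Such norms exist, by averaging over a finite group. They give a norm $|\cdot|_\tau$ for every $\tau:F\to\C$. As in Section \ref{prelim}, we obtain Euclidean norms $\|\cdot\|$ on
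\[
U=V_0\otimes_\Q\R\qquad\text{and}\qquad U'=V_0^\vee\otimes_\Q\R.
\]
These real vector spaces have dimension $m=dn$, and do not depend on $\xi$.

Let $\xi$ have class in $H^1_\Sigma(F,M)$, and let $v$ be infinite. Since $H^1(F_v,M)=0$, there are an $h_v\in M$ and an isomorphism $j_v:V_\xi\otimes F_v\to V_0\otimes F_v$ with
\begin{equation}\label{transport}
j_v\,a\,j_v^{-1}=u_{h_v}a\,u_{h_v}^{-1}\qquad\text{for all }a\in\cA\otimes_{\bar F}\bar F_v.
\end{equation}
We call $j=(j_v)$ a \textit{framing} of $\xi$. It gives isomorphisms $V_\xi\otimes_\Q\R\to U$ and $V_\xi^\vee\otimes_\Q\R\to U'$, both denoted by $j$. We pull back the norms along $j$.

With respect to these norms, $\cH$ acts on $V_\xi\otimes L$ by isometries at every complex embedding of $L$. For the embeddings that we have fixed, this follows from \eqref{transport}. The others differ from these by $\Gal(L/F)$, which normalises $\cH$, and by complex conjugation.

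\begin{lemma}\label{continuity}
Let $v$ be infinite, and let $b,b'\in\End(V_0\otimes\bar F_v)$. Suppose that $b$ and $b'$ have Hilbert--Schmidt norm at most $X$, and that $b-b'$ has Hilbert--Schmidt norm at most $\Delta$. Then
\[
\frac1{n^4}\sum_{x,y\in M}|B_b(x,y)-B_{b'}(x,y)|\le3\Delta X^2n^{-3/2}.
\]
\end{lemma}
\begin{proof}
For a function $f:M\to\C$, put $\|f\|_2^2=n^{-2}\sum_x|f(x)|^2$. The operators $u_x$ are unitary, and the $u_x/\sqrt n$ form an orthonormal basis of the space of endomorphisms. Hence $\|f_b\|_2$ is $n^{-1/2}$ times the Hilbert--Schmidt norm of $b$. For any three functions, applying Cauchy--Schwarz in $y$ and then in $x$ gives
\[
\frac1{n^4}\sum_{x,y}|f_1(x)f_2(y)f_3(-x-y)|\le\|f_1\|_2\|f_2\|_2\|f_3\|_2.
\]
Now write $B_b-B_{b'}$ as a sum of three such products, each with one factor $f_{b-b'}$ and two factors taken from $f_b$ and $f_{b'}$.
\end{proof}

\subsection{Short elements of rank one}
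For $s\in V_\xi$ and $w\in V_\xi^\vee$, let $s\otimes w\in\cA_\xi$ be the endomorphism $z\mapsto w(z)s$. Thus $f_{s\otimes w}(x)=w(u_xs)$. Put
\begin{equation}\label{Y}
Y=500\,\kappa_m\sqrt m\;\rho_0^{1/2}D_F^{1/d}.
\end{equation}

\begin{proposition}\label{short}
Let $\xi$ have class in $H^1_\Sigma(F,M)$. There are a framing $j$, and vectors $s\in V_\xi$ and $w\in V_\xi^\vee$, such that
\begin{enumerate}[label=(\roman*)]
\item $\|js\|\le Y$ and $\|jw\|\le Y$;
\item $f_{s\otimes w}$ takes values in $\fd^{-1}\cO_L$;
\item $f_{s\otimes w}$ vanishes on a proportion at most $1/40$ of $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\Lambda$ and $W$ as in Proposition \ref{lattice}. A framing makes them hermitian lattices, and $\cH$ acts on $W$ by isometric automorphisms. The largest submodule of $W$ of maximal slope is therefore stable under $\cH$. As $\cH$ spans $\End(V_\xi\otimes L)$, this submodule has full rank. So $W$ is semistable.

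Multiplying the framing by a positive real number, we arrange that $\mu(W)=\frac12\log\rho_0$. The inclusions
\[
\Lambda\otimes\cO_L\subset W,\qquad\Lambda^\vee\otimes\cO_L\subset\fd^{-1}W^\vee
\]
show that $\mu_{\max}(\Lambda)$ and $\mu_{\max}(\Lambda^\vee)$ are both at most $\frac12\log\rho_0$. By Lemma \ref{restriction}, we may apply Lemma \ref{random} to both $\Lambda_\Z$ and $(\Lambda^\vee)_\Z$, with $R=\rho_0^{1/2}D_F^{1/d}$. Choose $s\in\Lambda$ and $w\in\Lambda^\vee$ independently, according to the resulting measures.

Condition (ii) always holds, because $u_xs\in W\subset\fd^{-1}(\Lambda\otimes\cO_L)$. Condition (i) fails with probability at most $1/2$.

For (iii), fix $x\in M$. The probability that $s=0$ is at most $1/400$. If $s\ne0$, then $u_xs\neq0$, and so the $w\in V_\xi^\vee$ with $w(u_xs)=0$ form a proper $\Q$-subspace. Hence $f_{s\otimes w}(x)=0$ with probability at most $1/200$. By Markov's inequality, (iii) fails with probability at most $1/5$. Since $1/2+1/5<1$, some pair $(s,w)$ satisfies all three conditions.
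\end{proof}

\section{Bounding the Selmer group}\label{bounds}

We first bound the group $H^1_\Sigma(F,M)$, and then deduce the theorems of the introduction.

\begin{theorem}\label{unramified}
Let $p$ be odd, let $M$ be a symplectic module of order $n^2$, and let $\Sigma$ be a finite set of finite places at which $M$ is integral. With $\rho$ as in \eqref{rho},
\[
|H^1_\Sigma(F,M)|\le\Big(10^{17}\,d^2\rho^4\,n\,(2+\log dn)^4\Big)^{3dn}.
\]
\end{theorem}
\begin{proof}
For each class, choose a cocycle $\xi$ and data $(j,s,w)$ as in Proposition \ref{short}. This gives a point $(js,jw)\in U\times U'$. We equip $U\times U'$ with the maximum of the two Euclidean norms, so that all these points lie in the ball of radius $Y$. Put
\[
\theta=\frac{n^{3/2}}{96\,\rho_0^3\,Y^6}<1.
\]
We claim that the points attached to distinct classes are at distance greater than $\theta Y$.

Suppose that the points attached to $(\xi,j,s,w)$ and $(\xi',j',s',w')$ are at distance at most $\theta Y$. Put $a=s\otimes w$, $a'=s'\otimes w'$ and $C=B_a-B_{a'}$. By Lemma \ref{invariance}(ii) and Proposition \ref{short}(ii), the function $C$ is $G_F$-equivariant, and takes values in the fractional ideal $\fd^{-3}$ of $K$.

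Let $v$ be an infinite place, and put $b=j_vaj_v^{-1}$ and $b'=j'_va'(j'_v)^{-1}$. These endomorphisms of $V_0\otimes\bar F_v$ have Hilbert--Schmidt norm at most $Y^2$, and their difference has norm at most $2\theta Y^2$. By \eqref{transport} and Lemma \ref{invariance}(i), the functions $B_b$ and $B_{b'}$ are the images of $B_a$ and $B_{a'}$ under the fixed embedding $\nu:K\to\bar F_v\cong\C$. Lemma \ref{continuity} gives
\begin{equation}\label{small}
\frac1{n^4}\sum_{x,y\in M}|\nu(C(x,y))|\le6\,\theta\,Y^6n^{-3/2}=\frac1{16\rho_0^3}.
\end{equation}
Since $C$ is equivariant, the left side depends only on the place of $F$ below $\nu$. So \eqref{small} holds for every embedding $\nu:K\to\C$.

If $C(x,y)\ne0$, then $|\Nm_{K/\Q}C(x,y)|\ge\Nm(\fd)^{-3}$. By the inequality of arithmetic and geometric means, the average of $|\nu(C(x,y))|$ over all $\nu$ is then at least $\rho_0^{-3}$. Averaging \eqref{small} over $\nu$, we see that $C$ is non-zero on a proportion at most $1/16$ of $M^2$. By Proposition \ref{short}(iii), the function $B_a$ vanishes on a proportion at most $3/40$ of $M^2$. Since $1/16+3/40<1/6$, Proposition \ref{recover} shows that $\xi$ and $\xi'$ are cohomologous. This proves the claim.

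The balls of radius $\theta Y/2$ about our points are therefore disjoint. They lie in the ball of radius $(1+\theta/2)Y$ in a space of dimension $2dn$. Comparing volumes, we get
\[
|H^1_\Sigma(F,M)|\le(1+2/\theta)^{2dn}\le(3/\theta)^{2dn}.
\]
By \eqref{Y}, we have $3/\theta=288\cdot5000^6\,(2+\log dn)^6\,d^3n^{3/2}\rho^6$. The theorem follows, because $288^{2/3}\cdot5000^4<10^{17}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Let $M=A[p]$, so that $n=p^g$, and let $\Sigma$ be the set of places above $p$. By Lemma \ref{good}, we may apply Theorem \ref{unramified}.

We first bound $\rho$. Put $b=|\mathrm{GL}_{2g}(\Z/15\Z)|$. Over $F(A[15])$ the variety $A$ is semistable, and so inertia at any place not dividing $p$ acts unipotently on $A[p]$, see \cite[Expos\'e IX, 3.5 and 4.7]{SGA}. The ramification index in $K/F$ of a bad prime therefore divides $b$ times a power of $p$. The other primes outside $\Sigma$ are unramified. Lemma \ref{different} now gives
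\[
\rho\le b\,(D_FN)^{1/d}.
\]

A Selmer class is unramified at every place of good reduction not dividing $p$. So the kernel of the localisation map
\[
\Sel^{(p)}(A/F)\to\prod_{v\text{ bad or }v\mid p}A(F_v)/pA(F_v)
\]
is contained in $H^1_\Sigma(F,M)$. The factor at $v$ has order $|A(F_v)[p]|$ if $v\nmid p$, and order $p^{g[F_v:\Q_p]}|A(F_v)[p]|$ if $v\mid p$. There are at most $\log_2N$ bad primes, and at most $d$ primes above $p$. Hence the product has order at most
\[
n^{2\log_2N+3d}\le(2N^{1/d})^{3dn}.
\]
Finally, $(2+\log dn)^4\ll_gd(\log p)^4$. Combining these estimates with Theorem \ref{unramified} gives the stated bound. Taking logarithms to base $p$ gives the assertion about the dimension.
\end{proof}

Theorem \ref{main} is the case $A=E$ and $\cL=\cO_E(0_E)$. Its last sentence follows from the inequalities $t_p\le\dim\Sha(E/F)[p]\le\dim\Sel^{(p)}(E/F)$.

\begin{proof}[Proof of Theorem \ref{modules}]
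Take $\Sigma$ to be empty, and let $T$ consist of $S$ and the primes above $p$. Lemma \ref{different}, with $b=|\mathrm{GL}_{2g}(\Fp)|$, gives $\rho\ll_{F,S}p^{4g^2+1}$. By Theorem \ref{unramified}, the everywhere unramified classes form a space of dimension $O_{F,S,g}(p^g)$.

This space has codimension at most $\sum_{v\in T}\dim H^1(F_v,M)$ in the space of classes unramified outside $T$. By local duality and the local Euler characteristic formula \cite[I.2.3 and I.2.8]{Mil}, that sum is at most $4g(|S|+d)+2gd$, which does not depend on $p$.
\end{proof}

\end{document}
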